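\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cE}{\mathcal E}
\newcommand{\sA}{\mathscr A}
\newcommand{\Fs}{\mathscr F^{\rm str}}
\newcommand{\eps}{\varepsilon}
\newcommand{\normal}{\mathsf N}
\DeclareMathOperator{\Law}{Law}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title{Which projections of a Gaussian point cloud\\ can be found without storing it?}
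\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Consider $n$ standard Gaussian points in $\R^d$, with $n/d\to\alpha$. Montanari and Zhou asked which empirical distributions of $m$-dimensional projections can be found efficiently, and predicted that approximate message passing (AMP) gives the answer. The matching lower bound known so far assumes that the algorithm is a Lipschitz function of the data.

We drop all regularity assumptions and restrict only resources. Algorithms that make $T$ passes over the points with $S$ bits of memory, and compute without limit between reads, reach exactly the AMP distributions when $ST\le d^2/\mathrm{polylog}(d)$. This holds for every $m$, and for both spherical and binary weights. For every $\alpha>1$, the range of $ST$ is optimal up to logarithms. We describe the set explicitly and obtain a Parisi-type formula for the optimal value.

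The main tool is a simulation theorem that does not refer to any particular task. Up to a small perturbation in operator norm, every interactive protocol on small blocks of rows of a Gaussian matrix can be reproduced from matrix--vector products alone.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $X\in\R^{n\times d}$ have independent standard Gaussian rows $x_1,\dots,x_n$, where $n,d\to\infty$ and $n/d\to\alpha\in(0,\infty)$. Fix $m\ge1$, and let $O(d,m)$ be the set of $d\times m$ matrices with orthonormal columns. To $W\in O(d,m)$, with rows $w_1,\dots,w_d$, we attach two probability measures on $\R^m$:
\[
\widehat P_W=\frac1n\sum_{i=1}^n\delta_{W^\top x_i},\qquad
\widehat\rho_W=\frac1d\sum_{j=1}^d\delta_{\sqrt d\,w_j}.
\]
If $W$ is independent of the data, $\widehat P_W$ is nearly Gaussian \cite{DF}. A matrix $W$ that depends on the data can produce other distributions \cite{BKN,MZ22}. The search for such matrices includes the problem
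\begin{equation}\label{eq:opt}
\text{maximize}\quad H(W)=\frac1n\sum_{i=1}^nh(W^\top x_i)\quad\text{over }W\in O(d,m).
\end{equation}
For $m=1$ this is the spherical perceptron. Requiring $\widehat\rho_W$ to be supported on $\{\pm1\}$ gives the Ising perceptron. The free energies of these two models were determined recently \cite{OAI}; see also \cite{CM}.

Our subject is the algorithmic question. Montanari and Zhou \cite{MZ} computed the distributions reached by a two-stage AMP algorithm, and they expect that no polynomial-time algorithm does better in \eqref{eq:opt}. For $m=1$, Huang, Sellke and Sun \cite{HSS} proved that AMP is optimal among algorithms with a dimension-free Lipschitz constant. Their proof uses the branching overlap gap property \cite{GS,HS}, and so relies on the stability of the output under perturbations of the input.

Stability is not a computational resource. A cheap algorithm can lose it through one discontinuous decision, or by running a chaotic iteration for a long time. There are also problems in which an efficient algorithm succeeds in spite of an overlap gap \cite{LS}. It is therefore natural to ask whether the AMP threshold is the true limit for a class of algorithms defined by resources alone. We prove that it is.

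\begin{enumerate}
\item We determine the pairs $(\widehat\rho_W,\widehat P_W)$ that can be reached with $T$ passes over the data and $S$ bits of memory, when $ST\le d^2/\log^{27}d$. They are exactly those reached by AMP (Theorem \ref{thm:main}). The lower bound is unconditional. It covers gradient descent, cyclic stochastic gradient descent and discretized Langevin dynamics, run in finite precision for $d/\mathrm{polylog}(d)$ epochs. It also covers exhaustive search over anything that fits in memory.
\item We describe the reachable distributions by two covariance inequalities (Theorem \ref{thm:set}). We deduce exact thresholds for the spherical and Ising perceptrons (Corollary \ref{cor:value}). For every $\alpha>1$, one pass with $O(d^2\log d)$ bits reaches strictly more (Corollary \ref{cor:gap}).
\item We prove that communication about a Gaussian matrix can be replaced by matrix--vector products, whatever the protocol computes (Theorem \ref{thm:sim}). This is the core of the paper.
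\end{enumerate}
We do not treat all polynomial-time algorithms. By Corollary \ref{cor:gap}, extending our lower bound to them would imply $\mathsf P\ne\mathsf{NP}$. We also require the order of the points to be the same in every pass.

Section \ref{sec:results} states the results. Section \ref{sec:sim} proves the simulation theorem, Section \ref{sec:query} analyzes algorithms based on matrix--vector products, and Section \ref{sec:control} derives the explicit formulas.

\subsection*{Related work}
The closest results are those of \cite{MZ,HSS}. Lower bounds are also known for online algorithms, which must fix each weight irrevocably \cite{GKPX,JL}.

Memory and communication lower bounds for Gaussian data appear in \cite{Sha,SSV,DKS,DH}, and our streaming model is that of \cite{DH}. Those works concern an essentially unique target, such as a planted parameter or the solution of a linear system. Here nothing is planted, and the algorithm may choose among exponentially many solutions, each of which can be checked with $O(d\log d)$ bits of memory.

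Theorem \ref{thm:sim} is in the spirit of query-to-communication lifting \cite{RM,GPW}. From there we borrow the idea of querying a part of the input as soon as the transcript begins to carry information about it. Our input contains no gadget. The reduction of turnstile algorithms to linear sketches \cite{LNW} is also related, but it requires correctness under insertions and deletions. Our use of F\"ollmer's drift \cite{Fol,Leh} is influenced by \cite{Eld}. Section \ref{sec:query} builds on Gaussian conditioning \cite{Bol} and on the reduction of first order methods to AMP \cite{CMW,MW}.

\subsection*{Notations}
We write $|\cdot|$ for the Euclidean norm, and $\|\cdot\|$, $\|\cdot\|_F$ for the operator and Frobenius norms. For a subspace $V$, the orthogonal projections onto $V$ and $V^\perp$ are $P_V$ and $P_V^\perp$. Distances between probability measures are bounded Lipschitz distances; for pairs of measures we add the two distances. Logarithms are natural, and $\mathsf H$ is Shannon entropy. Constants $K$ depend only on $\alpha$ and $m$, and $d$ is assumed large. All maps are Borel measurable.

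\section{Main results}\label{sec:results}

\subsection{Algorithms with limited memory}
An \emph{$(S,T)$-algorithm} has a state in $\{0,1\}^S$ and reads the sequence $x_1,\dots,x_n$ a total of $T$ times. Each new state is an arbitrary function of the old state, the current point, the time, and a random seed independent of $X$. The output $W\in O(d,m)$ is an arbitrary function of the last state and the seed. Points are read exactly, and the seed does not count towards the memory. A sequence of such algorithms is \emph{admissible} if
\[
ST\le d^2/\log^{27}d .
\]

The next definition lists the state evolution limits of AMP, in orthonormal form.

\begin{defn}\label{def:scheme}
Let $L\ge 1$, and let $\mathsf g_0,\dots,\mathsf g_L,\mathsf h_0,\dots,\mathsf h_L$ be independent $\normal(0,1)$ variables. A \emph{scheme} consists of vectors $a_1,\dots,a_L\in\R^m$ with $\sum_ta_ta_t^\top=I_m$, and two families
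\[
\mathsf f_t=\mathsf f_t(\mathsf g_0,\dots,\mathsf g_{t-1}),\qquad
\mathsf u_t=\mathsf u_t(\mathsf h_0,\dots,\mathsf h_t),\qquad 1\le t\le L,
\]
each orthonormal in $L^2$. Set
\begin{equation}\label{eq:scheme}
\mathsf w=\sum_{t=1}^La_t\mathsf u_t,\qquad c_t=\E[\mathsf h_t\mathsf w],\qquad
U=\sum_{t=1}^La_t\mathsf g_t+\frac1{\sqrt\alpha}\sum_{t=1}^Lc_t\mathsf f_t .
\end{equation}
We denote by $\sA_{m,\alpha}$ the closure of the set of all pairs $(\Law(\mathsf w),\Law(U))$.
\end{defn}

The variables $\mathsf g_0,\mathsf h_0$ supply auxiliary randomness. Bessel's inequality gives $\sum_tc_tc_t^\top\preceq I_m$. Hence second moments are uniformly bounded, and $\sA_{m,\alpha}$ is compact.

\begin{thm}\label{thm:main}
Fix $m\ge1$ and $\alpha>0$.
\begin{itemize}
\item[$(a)$] \emph{Impossibility.} The output $W$ of any admissible sequence of algorithms satisfies
\[
\dist\big((\widehat\rho_W,\widehat P_W),\,\sA_{m,\alpha}\big)\to0\quad\text{in probability.}
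\]
\item[$(b)$] \emph{Achievability.} Let $(\rho,P)\in\sA_{m,\alpha}$ and $\eps>0$. There is a polynomial-time AMP algorithm with $T=O(1)$ and $S=O(d\log d)$ for which $(\widehat\rho_W,\widehat P_W)$ is within $\eps$ of $(\rho,P)$ with probability tending to one.
\end{itemize}
\end{thm}

\subsection{The set of reachable distributions}
Let $\Fs_{m,\alpha}$ be the set of $P$ such that $\widehat P_W\to P$ in probability for some admissible sequence.

Let $(B_t)_{t\in[0,1]}$ be a continuous centered Gaussian process in $\R^m$ with independent increments. We require its covariance $Q(t)$ to satisfy $\Tr Q(t)=mt$ and $Q(1)=I_m$. For $m=1$ this is standard Brownian motion. Let $\cF_t=\sigma(\omega,(B_s)_{s\le t})$, with $\omega$ an independent uniform variable.

\begin{thm}\label{thm:set}
The set $\Fs_{m,\alpha}$ is the closure of the set of laws of $B_1+Y$, where $B$ is any process as above and $Y$ is any $\cF_1$-measurable vector such that
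\begin{equation}\label{eq:budget}
\alpha\,\E[YY^\top]\preceq I_m,\qquad
\alpha\,\E\Cov(Y\mid\cF_t)\preceq I_m-Q(t)\quad\text{for all }t\in[0,1].
\end{equation}
\end{thm}

\subsection{Optimal values and a Parisi-type formula}
For bounded continuous $h$, the \emph{streaming value} of \eqref{eq:opt} is the supremum of those $v$ for which some admissible sequence has $\limsup\P(H(W)\ge v)>0$.

When $m=1$, the Parisi functional of \cite{MZ} is defined for bounded $\mu:[0,1]\to[0,\infty)$ and $c>0$ by
\[
\mathsf F(\mu,c)=f_\mu(0,0)+\frac1{2\alpha}\int_0^1\gamma(t)\,dt,\qquad \frac1{\gamma(t)}=c+\int_t^1\mu(s)\,ds .
\]
Here $\partial_tf_\mu+\frac12\mu(\partial_xf_\mu)^2+\frac12\partial_x^2f_\mu=0$, and $f_\mu(1,x)=\sup_u\{h(x+u)-u^2/(2c)\}$.

\begin{cor}\label{cor:value}
\begin{itemize}
\item[$(a)$] The streaming value equals $\max\{\int h\,dP:P\in\Fs_{m,\alpha}\}$.
\item[$(b)$] If $m=1$ and $h\in C^2(\R)$ is bounded and Lipschitz, it equals $\inf_{\mu\ge0,\,c>0}\mathsf F(\mu,c)$.
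\item[$(c)$] If $m=1$ and the output must lie in $\{\pm d^{-1/2}\}^d$, the streaming value equals
\[
\max\Big\{\int h\,dP:\ (\rho,P)\in\sA_{1,\alpha},\ \rho(\{\pm1\})=1\Big\}.
\]
\end{itemize}
\end{cor}

The formula predicted in \cite{MZ} for the true maximum is the same infimum, restricted to nondecreasing $\mu$. Thus limiting the memory removes the monotonicity constraint, as in the extended variational principle of \cite{EMS}. Part $(b)$ does not assume that the infimum is attained.

The next statement shows that the condition on $ST$ cannot be relaxed by more than logarithmic factors.

\begin{cor}\label{cor:gap}
Let $m=1$ and $\alpha>1$. There are $\eps,\Omega>0$ with the following property. Call a unit vector $w$ \emph{periodic} if $\frac1n\sum_i\dist(\nu\langle w,x_i\rangle,\mathbb Z)^2\le\eps^2$ for some $\nu\in[1,\Omega]$. One pass with $O(d^2\log d)$ bits finds a periodic vector with probability tending to one. Every admissible sequence finds one with probability tending to zero.
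\end{cor}

\subsection{A simulation theorem}
Partition $[n]$ into blocks $I_1,\dots,I_k$ of size at most $b$. Player $j$ holds the submatrix $X^{(j)}$ formed by the rows in $I_j$. In a \emph{protocol of length $C$}, the players write $C$ bits on a public board. The board determines who writes next, and each bit is an arbitrary function of the board and the writer's submatrix. The final board is the \emph{transcript}.

A \emph{query algorithm} is a randomized algorithm, of unlimited computational power, that sees a matrix $G$ only through exact products $Gu$ and $G^\top f$. It chooses the vectors $u,f$ adaptively.

\begin{thm}\label{thm:sim}
Let $1\le b\le d/\log^{13}d$ and $d\le C\le d^2$. For every protocol of length $C$ there is a query algorithm making at most $C/b$ queries with the following property. A run of the protocol on a standard Gaussian matrix $X$ can be coupled with a run of the algorithm on a standard Gaussian matrix $G$ so that, with probability at least $1-K/\log d$, the algorithm outputs the transcript and
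\[
\|X-G\|\le K(bd)^{1/4}\log^3d .
\]
\end{thm}

The error is $o(\sqrt d)$, whereas $\|X\|$ is of order $\sqrt d$. When $b$ is of order $d/\log^{13}d$, the theorem exchanges $d/\mathrm{polylog}(d)$ bits for one query. Conversely, $O(n/b)$ players can answer a query to polynomial accuracy with $d\,\mathrm{polylog}(d)$ bits.

\begin{rem}
Theorem \ref{thm:main}$(a)$ uses the streaming model only through Theorem \ref{thm:sim}. Applying the latter to $X^\top$ gives the same conclusion for algorithms that read the columns of $X$, such as cyclic coordinate descent.
\end{rem}

\section{From protocols to queries: Proof of Theorem \ref{thm:sim}}\label{sec:sim}

The \emph{score} of a transcript is the gradient of its log-likelihood with respect to a slightly noisy copy of the data. We construct increasing subspaces $F_t\subseteq\R^n$ and $V_t\subseteq\R^d$, outside which the score is always small in operator norm. The query algorithm will query these subspaces.

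The obstacle is that the large singular vectors of the score are not public. A player can announce them, but announcements are further communication and have their own score. However, a left singular vector inside a block costs only $O(b)$ bits, and we announce it only when its squared singular value is much larger than $b$. The successive layers of announcements therefore shrink geometrically.

Throughout this section,
\[
R=\lceil2\log_2d\rceil+1,\quad \delta=\sqrt{b/d}\,\log^4d,\quad t_*=d^{25R},\quad
\Lambda=\log t_*,\quad \tau^2=24b\Lambda,\quad\bar\tau=3R\tau .
\]
Note that $R\delta\to0$ and $\Lambda\asymp\log^2d$.

We use the following observation three times. Let $(M_t)_{t\le t_*}$ be a square integrable matrix-valued martingale. Let $\mathsf P_t$ be adapted orthogonal projections on the space of matrices, with mutually orthogonal ranges. By Jensen's inequality,
\begin{equation}\label{eq:bessel}
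\E\sum_t\|\mathsf P_tM_t\|_F^2\le\E\sum_t\|\mathsf P_tM_{t_*}\|_F^2\le\E\|M_{t_*}\|_F^2 .
\end{equation}

\subsection{Noisy copies and an extended protocol}
Let $\widetilde X,Z_1,\dots,Z_R$ be independent standard Gaussian $n\times d$ matrices. Define
\[
X_R=\sqrt{1-R\delta}\,\widetilde X,\qquad X_{r-1}=X_r+\sqrt\delta\,Z_r,\qquad X=X_0 .
\]
Put $Z_0=0$ and $\zeta_r=Z_r-Z_{r-1}$. The entries of $\zeta_r$ are i.i.d.\ Gaussian with variance at most $2$, and
\begin{equation}\label{eq:zeta}
\sum_{r=1}^R\zeta_r=Z_R,\qquad \zeta_r\text{ is independent of }(X_s)_{s\ne r-1}.
\end{equation}
Indeed, for $s\ge r$ the matrix $X_s$ involves neither $Z_r$ nor $Z_{r-1}$, and for $s\le r-2$ it involves only their sum.

We define a randomized protocol among \emph{agents} $(j,r)$, with $j\le k$ and \emph{level} $0\le r<R$. Agent $(j,r)$ holds $X_r^{(j)}$. We call the bits written in this protocol \emph{symbols}, and denote the first $t$ of them by $\Pi_t$. For $1\le r\le R$ consider the martingale
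\[
N^r_t=\E[\zeta_r\mid\cF^r_t],\qquad \cF^r_t=\sigma(X_r,\dots,X_R,\Pi_t),\qquad N^r_0=0 .
\]
In any protocol among the agents, the likelihood factorizes:
\[
\P(\Pi_t=\pi\mid X_0,\dots,X_R)=\prod_{j,r}p_{j,r}(\pi,X_r^{(j)}),
\]
where $p_{j,r}$ is the product of the probabilities of the symbols written by $(j,r)$. Hence the families $(X_r^{(j)})_{r\le R}$, $j\le k$, are conditionally independent given $\Pi_t$. Moreover, $X_R,\dots,X_0$ is a Markov chain. So on $\{\Pi_t=\pi\}$ the $j$-th block of $N^r_t$ is
\begin{equation}\label{eq:bayes}
N^{r,j}_t=\frac{\E\big[\zeta_r^{(j)}\prod_{s<r}p_{j,s}(\pi,X_s^{(j)})\,\big|\,X_r^{(j)}\big]}
{\E\big[\prod_{s<r}p_{j,s}(\pi,X_s^{(j)})\,\big|\,X_r^{(j)}\big]} .
\end{equation}
Thus agent $(j,r)$ can compute $N^{r,j}_t$, and this matrix changes only when an agent $(j,s)$ with $s<r$ writes. Formula \eqref{eq:bayes} depends only on the rules for the first $t$ symbols, so the following definition is not circular.

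\medskip\noindent\textbf{Sending a bit.} To \emph{send} a bit, an agent writes $M=d^{21}$ noisy copies of it, and then the bit itself. The copies are produced with independent coins, and each is correct with probability $\frac12+d^{-10}$.

\medskip\noindent\textbf{Audits.} Each agent $(j,r)$ with $r\ge1$ has a public subspace $F^{j,r}\subseteq\R^{I_j}$, initially zero. For each value of this subspace, fix a $\frac12$-net of the unit sphere of its orthogonal complement in $\R^{I_j}$, with at most $5^b<2^{3b}$ points. In an \emph{audit}, the agent looks for a point $f$ of the net with $|f^\top N_t^{r,j}|>\tau$.
\begin{itemize}
\item If there is one, the agent sends its index as a nonzero word of $3b$ bits. The vector $f$ is added to $F^{j,r}$ with the last symbol of the word, and the search is repeated.
\item If there is none, the agent sends $3b$ zeros and the audit ends.
\end{itemize}
At the end of an audit,
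\begin{equation}\label{eq:audit}
\|P_{F^{j,r}}^\perp N_t^{r,j}\|\le2\tau .
\end{equation}

\noindent\textbf{Schedule.} The agents of level $0$ send the bits of the given protocol. After each symbol written by $(j,r)$, the agents $(j,R-1),(j,R-2),\dots,(j,r+1)$ perform one audit each, in this order. Only then does the interrupted activity resume. The rule applies recursively to symbols written during audits.

\medskip
In one audit, the auditor writes at most $3b(b+1)(M+1)\le d^{24}$ symbols. By downward induction on $r$, a symbol of level $r$ generates at most $(1+d^{24})^{R-1-r}$ symbols, itself included. The total is therefore at most $t_*$, and we pad with zeros to exactly this length. The original transcript is a function of $\Pi_{t_*}$.

\subsection{The left subspaces}
Let $F_t\subseteq\R^n$ be the sum of all the spaces $F^{j,r}$ after $t$ symbols. It is determined by $\Pi_t$, and it is a direct sum over the blocks.

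\begin{lem}\label{lem:energy}
Let $\cE_r=\E\|N^r_{t_*}\|_F^2$. Then $\sum_{r=1}^R\cE_r\le7C$, $\cE_R\le11$, and $\E\dim F_{t_*}\le7C/\tau^2$.
\end{lem}
\begin{proof}
Let $\kappa_r$ be the expected number of vectors added at level $r$. These vectors are orthonormal in $\R^n$, and each satisfies $|f^\top N_t^r|>\tau$ when it is added. By \eqref{eq:bessel},
\begin{equation}\label{eq:count}
\tau^2\kappa_r\le\cE_r .
\end{equation}

Let $\beta_r$ be the string of all bits \emph{sent} at level $r$, in order, padded with zeros to length $t_*$. Clearly $\mathsf H(\beta_0)\le C\log2$. A binary string of length $t_*$ whose expected number of ones is $\theta$ has entropy at most $\theta\log(et_*/\theta)\le\theta\Lambda+1$. Therefore $\mathsf H(\beta_r)\le3b\kappa_r\Lambda+1$ for $r\ge1$.

The string $\beta_r$, the coins, and $(X_s)_{s\ne r}$ together determine $\Pi_{t_*}$. By \eqref{eq:zeta}, $\zeta_{r+1}$ is independent of the last two. A law with mean $z$ has relative entropy at least $|z|^2/(2v)$ with respect to $\normal(0,vI)$. Apply this to the conditional law of $\zeta_{r+1}$ given all three, whose expected relative entropy is at most $\mathsf H(\beta_r)$. With Jensen's inequality, we get
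\[
\cE_{r+1}\le4\,\mathsf H(\beta_r).
\]
Hence $\cE_1\le3C$. For $r\ge1$, \eqref{eq:count} and the choice of $\tau$ give $\cE_{r+1}\le\cE_r/2+4$. So $\cE_r\le3C\,2^{1-r}+8$, and the three claims follow from this and \eqref{eq:count}.
\end{proof}

The slow transmission of bits ensures that the martingales have only tiny jumps. We may then use $F_{t-1}$ at time $t$.

\begin{lem}\label{lem:jump}
Let $J=\max_{r,t}\|N^r_t-N^r_{t-1}\|_F$. Then $\E J\le d^{-8}$. Moreover, for all $j$, all $t\ge1$ and $1\le r<R$,
\begin{equation}\label{eq:block}
\|P_{F_{t-1}}^\perp N_t^{r,j}\|\le2\tau+J .
\end{equation}
\end{lem}
\begin{proof}
Whether symbol $t$ is a noisy copy or an exact one is determined by $\Pi_{t-1}$. For a noisy copy, Bayes' formula multiplies the conditional law of $\zeta_r$ by a density lying in $[1-5d^{-10},1+5d^{-10}]$. The jump is then at most $5d^{-10}\E[\|\zeta_r\|_F\mid\cF^r_{t-1}]$. By Doob's inequality, these jumps contribute at most $KRd^{-9}$ to $\E J$.

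Let $A_t$ be the event that symbol $t$ is exact and differs from the majority of its noisy copies. Hoeffding's inequality and a union bound give $\P(A_t)\le t_*e^{-2d}$. Given $\cF^r_{t-1}$, the jump at an exact symbol has mean zero and is constant on $A_t^c$. Hence
\[
\E\big[\|N^r_t-N^r_{t-1}\|_F\,;\ t\text{ exact}\big]\le2\,\E\big[\|N^r_t-N^r_{t-1}\|_F\,;\ A_t\big]\le2\sqrt{2nd\,\P(A_t)} .
\]
The sum over $r$ and $t$ is exponentially small. This proves the first claim.

For the second, let $t'\le t$ be the last time at which an agent $(j,s)$ with $s<r$ wrote. If there is none, $N_t^{r,j}=0$. Otherwise $N_t^{r,j}=N_{t'}^{r,j}$. Audits run in decreasing order of level, so $(j,r)$ completes an audit between any two symbols written by such agents. Thus either $N^{r,j}_{t'-1}=0$, or \eqref{eq:audit} holds at time $t'-1$. Adding one jump gives \eqref{eq:block}.
\end{proof}

\subsection{The right subspaces}
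Lemma \ref{lem:jump} controls one block at a time. We now use conditional independence to control all blocks together.

\begin{prop}\label{prop:right}
There are increasing subspaces $V_t\subseteq\R^d$, determined by $\Pi_t$, with $V_0=\{0\}$ and $\E\dim V_{t_*}\le C/\tau^2$, such that
\[
\Xi:=\max_{1\le t\le t_*}\Big\|P_{F_{t-1}}^\perp\Big(\sum_{r=1}^RN_t^r\Big)P_{V_{t-1}}^\perp\Big\|
\qquad\text{satisfies}\qquad \|\Xi\|_{L^2}\le2\bar\tau\sqrt\Lambda .
\]
\end{prop}
\begin{proof}
Put $D_t=\sum_{r<R}N^r_t$, and let $A_{t,j}$ be the $j$-th block of $P_{F_{t-1}}^\perp D_t$. Define
\[
S_{t,j}=A_{t,j}^\top A_{t,j}\,\mathbf 1\{\|A_{t,j}\|\le\bar\tau\},\qquad
\Sigma_t=\sum_j\E[S_{t,j}\mid\Pi_t],\qquad\Sigma_0=0 .
\]
By \eqref{eq:block}, all the indicators equal one when $J\le\tau$. The $j$-th terms of $\Sigma_{t-1}$ and $\Sigma_t$ agree unless an agent of block $j$ wrote symbol $t-1$ or symbol $t$. Therefore $\Sigma_t\preceq\Sigma_{t-1}+2\bar\tau^2I$.

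Let $U_t$ be spanned by the eigenvectors of $P_{V_{t-1}}^\perp\Sigma_tP_{V_{t-1}}^\perp$ with eigenvalue larger than $\bar\tau^2$, and set $V_t=V_{t-1}\oplus U_t$. Then $\|P_{V_t}^\perp\Sigma_tP_{V_t}^\perp\|\le\bar\tau^2$ for all $t$, and consequently
\begin{equation}\label{eq:mean}
\|P_{V_{t-1}}^\perp\Sigma_tP_{V_{t-1}}^\perp\|\le3\bar\tau^2 .
\end{equation}
The bound on the dimension follows from \eqref{eq:bessel} and Lemma \ref{lem:energy}:
\[
\bar\tau^2\,\E\dim V_{t_*}\le\E\sum_t\Tr(P_{U_t}\Sigma_t)\le\E\sum_t\|D_tP_{U_t}\|_F^2\le R\sum_r\cE_r\le7RC .
\]

The matrix Chernoff inequality \cite{Tro} states that independent $d\times d$ matrices $0\preceq Y_j\preceq I$ satisfy
\[
\P\Big(\Big\|\sum_jY_j\Big\|\ge x\Big)\le d\exp\Big((e-1)\Big\|\sum_j\E Y_j\Big\|-x\Big).
\]
Apply it conditionally on $\Pi_t$, with $Y_j=\bar\tau^{-2}P_{V_{t-1}}^\perp S_{t,j}P_{V_{t-1}}^\perp$ and $x=2\Lambda$. Use \eqref{eq:mean}, a union bound over $t$, and $\P(J>\tau)\le d^{-8}$. Outside an event of probability at most $2d^{-8}$, we obtain
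\[
\max_t\|P_{F_{t-1}}^\perp D_tP_{V_{t-1}}^\perp\|\le\bar\tau\sqrt{2\Lambda} .
\]
By Doob's inequality, $\max_t\|D_t\|_F$ has $L^4$ norm at most $KRd$. So the exceptional event contributes $o(1)$ in $L^2$. Finally, $\max_t\|N_t^R\|_F$ has $L^2$ norm at most $2\sqrt{11}$.
\end{proof}

No agent has level $R$. Hence, for every $\pi$ of positive probability, $p_\pi(\widetilde X)=\P(\Pi_t=\pi\mid\widetilde X)$ is a Gaussian convolution of a bounded function of $X_{R-1}$. It is positive and smooth, with bounded derivatives. By differentiating the Gaussian kernel and using \eqref{eq:zeta}, we find that the score is
\begin{equation}\label{eq:score}
\Gamma_t:=\nabla\log p_{\Pi_t}(\widetilde X)
=\sqrt{\frac{1-R\delta}{\delta}}\;\E[Z_R\mid\widetilde X,\Pi_t]
=\sqrt{\frac{1-R\delta}{\delta}}\;\E\Big[\sum_{r=1}^RN_t^r\,\Big|\,\widetilde X,\Pi_t\Big].
\end{equation}
It is a martingale for $\sigma(\widetilde X,\Pi_t)$, and $\E\|\Gamma_{t_*}\|_F^2\le7RC/\delta$.

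\subsection{The coupling}
We introduce an observer who reads the symbols and uncovers $\widetilde X$ piece by piece. The observer keeps subspaces $\widehat F\subseteq\R^n$ and $\widehat V\subseteq\R^d$, initially zero.
\begin{itemize}
\item A \emph{right probe} at a unit vector $u\perp\widehat V$ reveals $z=P_{\widehat F}^\perp\widetilde Xu$ and adds $u$ to $\widehat V$.
\item A \emph{left probe} at a unit vector $f\perp\widehat F$ reveals $z=P_{\widehat V}^\perp\widetilde X^\top f$ and adds $f$ to $\widehat F$.
\end{itemize}
The hidden part of the matrix is always $P_{\widehat F}^\perp\widetilde XP_{\widehat V}^\perp$.

After reading symbol $t$, the observer probes until $\widehat F\supseteq F_t$ and $\widehat V\supseteq V_t$, using normalized projections of vectors of $F_t$ and $V_t$. This takes at most $\dim F_{t_*}+\dim V_{t_*}$ probes in total. At the very end, the observer makes \emph{closing} probes until $\widehat V=\R^d$. We will insert some further probes, called \emph{repairs}, below. If $t_s$ symbols have been read before probe $s$, then at that probe
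\begin{equation}\label{eq:contain}
\widehat F\supseteq F_{t_s-1},\qquad\widehat V\supseteq V_{t_s-1}.
\end{equation}

The answer $z_s$ to probe $s$ is shown gradually, as the path $\theta\mapsto\theta z_s+\mathsf b_s(\theta)$ on $[0,1]$. Here $\mathsf b_s$ is an independent standard Brownian bridge, projected onto the space in which $z_s$ lives. Let $\cG_{s,\theta}$ be generated by everything seen up to time $\theta$ of probe $s$. We use the following form of F\"ollmer's construction.

\begin{lem}[\cite{Fol,Leh}]\label{lem:follmer}
Let $z$ have density $\varphi$ with respect to the standard Gaussian measure, where $\varphi$ is positive, smooth and bounded, with bounded derivatives. Let $z_\theta=\theta z+\mathsf b(\theta)$ for an independent standard Brownian bridge $\mathsf b$. Then
\[
z-\int_0^1\E\big[\nabla\log\varphi(z)\,\big|\,(z_{\theta'})_{\theta'\le\theta}\big]\,d\theta
\]
is a standard Gaussian vector.
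\end{lem}

This is Girsanov's theorem for the path $(z_\theta)$, whose density with respect to Wiener measure is $\varphi(z_1)$.

Given $\cG_{s,0}$, the hidden part of $\widetilde X$ has the standard Gaussian law reweighted by $p_{\Pi_{t_s}}(\widetilde X)$. For a right probe at $u_s$, the conditional density $\varphi$ of $z_s$ is obtained by integrating out the other hidden coordinates. Hence $\nabla\log\varphi(z_s)=\E[P_{\widehat F}^\perp\Gamma_{t_s}u_s\mid\cG_{s,0},z_s]$. By Lemma \ref{lem:follmer},
\begin{equation}\label{eq:drift}
z_s=g_s+e_s,\qquad e_s=\int_0^1P_{\widehat F}^\perp\,\E[\Gamma_{t_s}\mid\cG_{s,\theta}]\,u_s\,d\theta,
\end{equation}
where $g_s$ is standard Gaussian on $\widehat F^\perp$ given $\cG_{s,0}$. The observer knows both $g_s$ and $e_s$ after the probe. For a left probe at $f_s$ we use the transposed formula.

Set $\lambda=\delta^{-1/2}\bar\tau\sqrt\Lambda\log d$, so that $\lambda\log d\le K(bd)^{1/4}\log^3d$.

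\begin{lem}\label{lem:drift}
Whatever rule the observer uses to insert repairs,
\[
\E\max_s|e_s|\le\frac{4\lambda}{\log d},\qquad \E\sum_s|e_s|^2\le\frac{7RC}\delta .
\]
\end{lem}
\begin{proof}
Let $\mathcal H_t$ be generated by $\widetilde X$, $\Pi_t$ and all the bridges before projection. The probes made after symbol $t$ and before symbol $t+1$ are $\mathcal H_t$-measurable, as is everything seen until then. The bridges are independent of all other variables, so \eqref{eq:score} also holds with conditioning on $\mathcal H_t$. The tower property and \eqref{eq:contain} give
\[
|e_s|\le\delta^{-1/2}\int_0^1\E[\Xi\mid\cG_{s,\theta}]\,d\theta .
\]
For fixed $\theta$ the integrand is a martingale in $s$. Doob's inequality and Proposition \ref{prop:right} give the first bound.

Each probe uncovers the orthogonal projection of $\widetilde X$ onto a space of matrices, and these spaces are mutually orthogonal. Let $\mathsf P_t$ be the projection onto the sum of those with $t_s=t$. By \eqref{eq:drift} and Jensen's inequality, $\E\sum_s|e_s|^2\le\E\sum_t\|\mathsf P_t\Gamma_t\|_F^2$. Now apply \eqref{eq:bessel} in the filtration $(\mathcal H_t)$.
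\end{proof}

\subsection{Repairs and the end of the proof}
Each error $e_s$ is small, but many of them could point in the same direction. Repairs prevent this. Consider the running sums
\[
\Delta=\sum_{s\text{ right}}e_su_s^\top,\qquad\Delta'=\sum_{s\text{ left}}f_se_s^\top .
\]
If $\|P_{\widehat F}^\perp\Delta\|>\lambda$ after a right probe, the observer immediately makes a left probe at a top left singular vector of $P_{\widehat F}^\perp\Delta$. If $\|\Delta'P_{\widehat V}^\perp\|>\lambda$ after a left probe, the observer immediately makes a right probe at a top right singular vector of $\Delta'P_{\widehat V}^\perp$. These are the repairs. One repair may trigger another.

\begin{lem}\label{lem:repair}
There are at most $\lambda^{-2}\sum_s|e_s|^2$ repairs. If $\max_s|e_s|\le\lambda$, the final sums satisfy $\|\Delta\|+\|\Delta'\|\le K\lambda\log d$.
\end{lem}
\begin{proof}
By symmetry it suffices to consider $\Delta$ and the left repairs. The quantity $\|P_{\widehat F}^\perp\Delta\|_F^2$ increases by $|e_s|^2$ at a right probe. It does not increase at a left probe, and it decreases by more than $\lambda^2$ at a left repair. This proves the first claim.

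Just before every right probe we have $\|P_{\widehat F}^\perp\Delta\|\le\lambda$. Indeed, a right probe is an update of rank one. By induction it leaves at most one singular value above $\lambda$, and the repair removes that one.

Number the right probes $1,\dots,d$. Let $\widehat F_i$ be the left subspace just before the $i$-th one, and put $\widehat F_{d+1}=\R^n$. Let $P_i$ be the projection onto $\widehat F_{i+1}\cap\widehat F_i^\perp$. Since $e_i\perp\widehat F_i$,
\[
\Delta=\sum_{i\le i'}P_{i'}e_iu_i^\top .
\]
The terms with $i=i'$ sum to a matrix of norm at most $\max_i|e_i|$. The pairs $i<i'$ are partitioned by the rectangles $I\times I'$, where $I,I'$ are the left and right halves of a dyadic interval. With $i_0=\min I'$, the sum over $I\times I'$ is obtained from $P_{\widehat F_{i_0}}^\perp\sum_{i<i_0}e_iu_i^\top$ by applying projections on both sides. Its norm is thus at most $\lambda$. Rectangles of the same scale give matrices with orthogonal row spaces and orthogonal column spaces. Summing over scales, $\|\Delta\|\le\lambda(1+\lceil\log_2d\rceil)$.
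\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sim}]
After the closing probes, all of $\widetilde X$ has been uncovered. Define
\begin{equation}\label{eq:G}
G=\widetilde X-\Delta-\Delta'=\sum_{s\text{ right}}g_su_s^\top+\sum_{s\text{ left}}f_sg_s^\top .
\end{equation}
The following query algorithm, run on a standard Gaussian matrix $G'$, generates a copy of the observer's history. It samples each new symbol from its conditional law given the history. At a right probe it queries $G'u_s$. It then samples the path of that probe from its conditional law given the history and given $g_s=P_{\widehat F}^\perp G'u_s$. Left probes are handled in the same way.

Given the past, $P_{\widehat F}^\perp G'P_{\widehat V}^\perp$ is standard Gaussian on the hidden space. So each $g_s$ has the correct conditional law, and by induction the whole history has the correct law. Moreover, $G'$ is the function of the history given by the last expression in \eqref{eq:G}. We conclude that $G$ is standard Gaussian, and that the observer's history is a run of the algorithm on $G$.

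The algorithm can stop and output the transcript once it has sampled symbol $t_*$. By Lemmas \ref{lem:energy}, \ref{lem:drift}, \ref{lem:repair} and Proposition \ref{prop:right}, the expected number of queries until then is at most
\[
\frac{8C}{\tau^2}+\frac{7RC}{\delta\lambda^2}\le\frac{KC}{b\log^2d}.
\]
We abort rather than exceed $C/b$ queries, which happens with probability at most $K/\log^2d$. By Lemmas \ref{lem:drift} and \ref{lem:repair}, $\|\widetilde X-G\|\le K\lambda\log d$ with probability at least $1-4/\log d$. Finally, $X-\widetilde X$ has i.i.d.\ Gaussian entries of variance at most $2R\delta$. Except with exponentially small probability, its norm is at most $K\sqrt{R\delta d}\le K(bd)^{1/4}\log^3d$.
\end{proof}

\section{From queries to AMP: Proof of Theorem \ref{thm:main}}\label{sec:query}

\subsection{Algorithms with sublinearly many queries}

\begin{prop}\label{prop:query}
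Suppose that a query algorithm makes $o(d)$ queries to a standard Gaussian matrix $G$ and outputs $W\in O(d,m)$. Define $\widehat P_W$ from the rows of $GW$. Then the distance from $(\widehat\rho_W,\widehat P_W)$ to $\sA_{m,\alpha}$ tends to zero in probability.
\end{prop}

State evolution is not available here, because the algorithm may be discontinuous and the number of steps diverges. Instead we show that a uniformly random coordinate of the run is itself close to a scheme.

\begin{proof}
\textbf{Step 1: normal form.} Add the columns of $W$ as final queries. Orthonormalize the queries on each side, and insert dummy queries so that the sides alternate. We may then assume that the queries are $G^\top f_1,Gu_1,\dots,G^\top f_L,Gu_L$, where both families are orthonormal, $L\to\infty$ and $L=o(d)$. Also,
\[
W=\sum_tu_ta_t^\top,\qquad a_t=W^\top u_t,\qquad\sum_ta_ta_t^\top=I_m .
\]
In this proof, $F_t$ and $V_t$ are the spans of the first $t$ vectors of the two families. With independent standard Gaussian vectors $h'_t,g'_t$, put
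\[
h_t=P_{V_{t-1}}^\perp G^\top f_t+P_{V_{t-1}}h_t',\qquad g_t=P_{F_t}^\perp Gu_t+P_{F_t}g_t' .
\]
By Gaussian conditioning, $h_1,g_1,\dots,h_L,g_L$ are independent standard Gaussian vectors, independent of the seed. The vector $f_t$ is a function of the seed and $(h_s,g_s)_{s<t}$. The vector $u_t$ is a function of these and $h_t$.

For $s\le t$ we have $\langle f_s,Gu_t\rangle=\langle h_s,u_t\rangle$, and for $s>t$ we have $\langle h_s,u_t\rangle=\langle h_s',u_t\rangle$. Therefore
\[
Gu_t=g_t+\sum_{s=1}^Lf_s\big(\langle h_s,u_t\rangle-\Theta_{st}\big),\qquad
\Theta_{st}=\begin{cases}\langle f_s,g_t'\rangle,&s\le t,\\ \langle h_s',u_t\rangle,&s>t.\end{cases}
\]
The $L\times L$ matrix $\Theta$ is standard Gaussian. With probability tending to one,
\begin{equation}\label{eq:good}
\|\Theta\|\le3\sqrt L,\quad\|[h_1,\dots,h_L]\|\le2\sqrt d,\quad\|[g_1,\dots,g_L]\|\le2\sqrt n,\quad\|G\|\le K\sqrt d .
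\end{equation}
Put $\hat c_t=W^\top h_t/\sqrt d$. On the event \eqref{eq:good},
\begin{equation}\label{eq:GW}
\Big\|GW-\sum_tg_ta_t^\top-\sqrt d\sum_tf_t\hat c_t^\top\Big\|_F\le3\sqrt{mL}=o(\sqrt d).
\end{equation}

\noindent\textbf{Step 2: freezing the coefficients.} Suppose that, along a subsequence, the distance exceeds $\eps$ with probability at least $\eps$. Fix $\eta>0$. On \eqref{eq:good}, the pair $(\widehat\rho_W,\widehat P_W)$ lies in a fixed compact set, and $(a,\hat c)$ lies in a ball of radius $3\sqrt m$ in $\R^{2Lm}$. This ball can be covered by $e^{o(d)}$ sets of diameter $\eta$.

Hence there is an event $A$, with $\P(A)\ge e^{-o(d)}$, on which the following hold: the bounds \eqref{eq:good} are satisfied, the distance exceeds $\eps$, and $a,\hat c,\widehat\rho_W,\widehat P_W$ are each within $\eta$ of their values $a^0,c^0,\rho^0,P^0$ at one fixed point of $A$.

Let $\Q=\P(\,\cdot\mid A)$, and write $\xi_1,\dots,\xi_{2L}$ for $h_1,g_1,\dots,h_L,g_L$. For each $l$, take the $\Q$-law of $\xi_l$ given the seed and $\xi_{<l}$, and couple it to the standard Gaussian law, optimally for the quadratic cost. Use this coupling and fresh randomness to sample $\tilde\xi_l$ from the seed and $\xi_{\le l}$. Then $\tilde\xi_l$ is standard Gaussian and independent of the seed, $\xi_{<l}$ and $\tilde\xi_{<l}$.

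Talagrand's inequality \cite{Tal} bounds the quadratic transport cost to the standard Gaussian law by twice the relative entropy. With the chain rule for relative entropy, it gives
\begin{equation}\label{eq:T2}
\E_\Q\sum_t\big(|h_t-\tilde h_t|^2+|g_t-\tilde g_t|^2\big)\le2\log\frac1{\P(A)}=o(d).
\end{equation}

\noindent\textbf{Step 3: a random coordinate.} Under $\Q$, draw $i\in[n]$ and $j\in[d]$ uniformly and independently of everything else. Set
\[
\mathsf g_t=\tilde g_t(i),\quad\mathsf f_t=\sqrt n\,f_t(i),\qquad\mathsf h_t=\tilde h_t(j),\quad\mathsf u_t=\sqrt d\,u_t(j).
\]
The families $(\mathsf f_t)$ and $(\mathsf u_t)$ are orthonormal in $L^2$. The variable $\mathsf g_t$ is $\normal(0,1)$ and independent of $(\mathsf g_{<t},\mathsf f_{\le t})$. Likewise $\mathsf h_t$ is $\normal(0,1)$ and independent of $(\mathsf h_{<t},\mathsf u_{<t})$. By successive conditional sampling, each of the two sequences can be realized in the form required by Definition \ref{def:scheme}. Together with the vectors $a_t^0$, they define a scheme.

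Let $W^0=\sum_tu_t(a_t^0)^\top$, so that $\|W^0-W\|_F\le\eta$. The coefficients of the scheme are $c_t=\E_\Q[(W^0)^\top\tilde h_t]/\sqrt d$. By \eqref{eq:good} and \eqref{eq:T2}, they satisfy $|c-c^0|\le3\eta+o(1)$ in $\R^{Lm}$. Now compare \eqref{eq:scheme} with \eqref{eq:GW}, using \eqref{eq:good} and \eqref{eq:T2} again. In $L^2(\Q)$, the vector $U$ is within $K\eta+o(1)$ of row $i$ of $GW$, and $\mathsf w$ is within $\eta$ of row $j$ of $\sqrt d\,W$.

These two rows have laws $\E_\Q\widehat P_W$ and $\E_\Q\widehat\rho_W$, which by convexity are within $\eta$ of $P^0$ and $\rho^0$. So $(\rho^0,P^0)$ is within $K\eta+o(1)$ of $\sA_{m,\alpha}$. For small $\eta$ this is a contradiction.
\end{proof}

\subsection{Proof of $(a)$: Impossibility}
By fixing the seed, we may assume that the algorithms are deterministic. Split the rows into $k=\lceil n/b\rceil$ consecutive blocks of size at most $b=\lfloor d/\log^{13}d\rfloor$. The players run the algorithm in turn, each writing the state on the board after processing the block. This is a protocol of length $C=\max(kST,d)$, after padding, and its transcript determines $W$.

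Admissibility gives $C/b=O(d/\log d)$. By Theorem \ref{thm:sim}, with probability tending to one, the same $W$ is computed from $o(d)$ queries to $G$, and $\|XW-GW\|_F=o(\sqrt n)$. The claim follows from Proposition \ref{prop:query}.\qed

\subsection{Proof of $(b)$: Achievability}
Take a scheme whose laws are close to $(\rho,P)$. Approximate its functions in $L^2$ by smooth Lipschitz functions, and apply the Gram--Schmidt procedure, which respects the order of dependence. We may thus assume that all $\mathsf f_t,\mathsf u_t$ are smooth and Lipschitz.

Draw standard Gaussian vectors $g^0\in\R^n$ and $h^0\in\R^d$. With functions applied to each coordinate, iterate
\begin{align*}
f^t&=\mathsf f_t(g^0,\dots,g^{t-1}),& h^t&=\frac1{\sqrt n}X^\top f^t-\sqrt\alpha\sum_{1\le s<t}\E[\mathsf f_t\mathsf g_s]\,u^s,\\
u^t&=\mathsf u_t(h^0,\dots,h^t),& g^t&=\frac1{\sqrt d}Xu^t-\frac1{\sqrt\alpha}\sum_{1\le s\le t}\E[\mathsf u_t\mathsf h_s]\,f^s .
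\end{align*}
By Gaussian integration by parts, the sums are the Onsager corrections of AMP. State evolution (\cite{JM}; see also \cite[Section 4.1]{MZ}) states that the empirical laws of the rows of $(g^0,\dots,g^L)$ and $(h^0,\dots,h^L)$ converge, together with their second moments, to centered Gaussian laws. In each limit, coordinate $0$ is independent of the others, whose covariances are $\E[\mathsf u_s\mathsf u_t]$ and $\E[\mathsf f_s\mathsf f_t]$ respectively. By induction, both are the identity.

Let $W'=d^{-1/2}\sum_tu^ta_t^\top$. Then $W'^\top W'\to I_m$ and
\[
XW'=\sum_tg^ta_t^\top+\alpha^{-1/2}\sum_tf^tc_t^\top .
\]
So $W=W'(W'^\top W')^{-1/2}$ has the limiting laws \eqref{eq:scheme}. Each product with $X$ or $X^\top$ takes one pass, and $O(L)$ vectors are stored. The functions are Lipschitz and $\|X\|\le K\sqrt d$ with high probability, so $O(\log d)$ bits per number make the rounding errors negligible.\qed

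\section{Explicit formulas: Proofs of Theorem \ref{thm:set} and the corollaries}\label{sec:control}

\subsection{Proof of Theorem \ref{thm:set}}
By Theorem \ref{thm:main}, compactness, and a diagonal argument, $\Fs_{m,\alpha}$ is the closure of the set of laws of $U$ in \eqref{eq:scheme}.

\medskip\noindent\textbf{Schemes satisfy \eqref{eq:budget}.} Let $B$ reveal the increments $a_t\mathsf g_t$ in order, the $t$-th one as a Brownian path on an interval of length $|a_t|^2/m$. Let $\omega$ encode $\mathsf g_0$ and those $\mathsf g_t$ with $a_t=0$. Then $U=B_1+Y$ for $Y=\alpha^{-1/2}\sum_sc_s\mathsf f_s$.

For $s>t\ge0$ we have $c_s=\E[\mathsf h_s\sum_{r>t}a_r\mathsf u_r]$. Bessel's inequality gives
\[
\sum_{s>t}c_sc_s^\top\preceq\sum_{s>t}a_sa_s^\top .
\]
The case $t=0$ is the first constraint. During the $t$-th interval, $\mathsf f_1,\dots,\mathsf f_t$ are already measurable and $I_m-Q\succeq\sum_{s>t}a_sa_s^\top$. This gives the second constraint.

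\medskip\noindent\textbf{The converse.} We prove slightly more:
\begin{quote}
$(\ast)$ If \eqref{eq:budget} holds with $\eps I_m$ added to both right sides, where $\eps\in(0,1)$, then $\Law(B_1+Y)$ is within $K\sqrt\eps$ of $\Fs_{m,\alpha}$.
\end{quote}
The construction is a probabilistic version of interpolation by triangular operators \cite{Lan}.

Choose $0=t_0<\dots<t_{p-1}=1$ with $Q(t_r)-Q(t_{r-1})\preceq\eps I_m$. Let $G_r=B_{t_r}-B_{t_{r-1}}$ for $1\le r<p$, and let $G_p\sim\normal(0,2\eps I_m)$ be independent of everything. Let $D_1=\E[Y\mid\cF_0]$, and $D_r=\E[Y\mid\cF_{t_{r-1}}]-\E[Y\mid\cF_{t_{r-2}}]$ for $2\le r\le p$. Divide all these vectors by $\sqrt{1+2\eps}$. Then $\sum_r(G_r+D_r)$ is within $K\sqrt\eps$ of $B_1+Y$ in $L^2$.

Put $Q_r=\E[G_rG_r^\top]$ and $R_r=\alpha\E[D_rD_r^\top]$. Then $\sum_rQ_r=I_m$, and the hypothesis implies
\[
S_r:=\sum_{s>r}(Q_s-R_s)\succeq0,\qquad0\le r\le p .
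\]
Set $R_0=S_0$, so that $\sum_{r\ge0}R_r=I_m$. Take independent vectors $\xi_r\sim\normal(0,R_r)$ for $0\le r\le p$. We rebuild the sequence $(G_r,D_r)$ from them, using auxiliary randomness. Start from $\chi_0=\xi_0$, and for $r=1,\dots,p$:
\begin{itemize}
\item sample $D_r$ from its conditional law given $(G_s,D_s)_{s<r}$;
\item split $\chi_{r-1}+\xi_r\sim\normal(0,Q_r+S_r)$ as $G_r+\chi_r$, with independent terms of laws $\normal(0,Q_r)$ and $\normal(0,S_r)$.
\end{itemize}
By induction, $\chi_r$ is independent of $(G_s,D_s)_{s\le r}$. So the rebuilt sequence has the original law. Since $S_p=0$, we have $\sum_r\xi_r=\sum_rG_r$.

For each $r$, write $R_r=\sum_ia_{ri}a_{ri}^\top$ with linearly independent vectors $a_{ri}$. Expand
\[
\xi_r=\sum_ia_{ri}\mathsf g_{ri}\quad(r\ge0),\qquad \sqrt\alpha\,D_r=\sum_ia_{ri}\mathsf f_{ri}\quad(r\ge1).
\]
The $\mathsf g_{ri}$ are independent standard Gaussians. The $\mathsf f_{ri}$ are orthonormal, because martingale differences are orthogonal. They depend only on $\xi_{<r}$ and the auxiliary randomness. Take $\mathsf u_{ri}=\mathsf h_{ri}$ for $r\ge1$, and let $\mathsf f_{0i},\mathsf u_{0i}$ be independent auxiliary signs. In lexicographic order this is a scheme, with $c_{0i}=0$ and $c_{ri}=a_{ri}$ for $r\ge1$. Its variable $U$ equals $\sum_r(G_r+D_r)$. This proves $(\ast)$, and the theorem follows as $\eps\to0$.\qed

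\subsection{Proof of Corollary \ref{cor:value}}
Part $(a)$ and the upper bound in $(c)$ follow from Theorem \ref{thm:main} and compactness. For the lower bound in $(c)$, suppose that $|w|=1$ and that $\widehat\rho_w$ is within $\eps$ of a law on $\{\pm1\}$. Then
\[
\big|w-d^{-1/2}\operatorname{sign}(w)\big|^2=2-2\int|x|\,\widehat\rho_w(dx)\le K\eps .
\]
Since $\|X\|\le K\sqrt d$ with high probability, rounding changes $\widehat P_w$ by at most $K\sqrt\eps$.

We turn to $(b)$. The variational formula of \cite[Section 3.4]{MZ}, in the case $q=0$, states that
\[
\mathsf F(\mu,c)=\sup_{y,\phi}\E\Big[h\Big(y+\int_0^1(1+\phi_t)\,dB_t\Big)-\frac{\gamma(0)}2y^2-\frac12\int_0^1\gamma(t)\Big(\phi_t^2-\frac1\alpha\Big)dt\Big].
\]
The supremum is over $y\in\R$ and square integrable progressive processes $\phi$. It does not change if both may also depend on $\omega$. Write
\[
s_Y=\E Y^2-\frac1\alpha,\qquad\psi_Y(t)=\E\Var(Y\mid\cF_t)-\frac{1-t}\alpha .
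\]
Martingale representation and integration by parts give
\begin{equation}\label{eq:lagrange}
\mathsf F(\mu,c)=\sup_{Y\in L^2(\cF_1)}\Big\{\E h(B_1+Y)-\frac{\gamma(0)}2s_Y-\frac12\int_0^1\gamma'(t)\psi_Y(t)\,dt\Big\}.
\end{equation}
The constraints \eqref{eq:budget} read $s_Y\le0$ and $\psi_Y\le0$. Since $\gamma'=\mu\gamma^2\ge0$, we see that $\mathsf F(\mu,c)$ is at least the streaming value.

Conversely, let $v$ exceed the streaming value. Let $\mathcal C\subseteq\R^2\times L^1[0,1]$ consist of the triples $(x,s,\psi)$ such that $x\le\E h(B_1+Y)$, $s\ge s_Y$ and $\psi\ge\psi_Y$ for some $Y$. This set is convex, because $\omega$ can be used to mix two choices of $Y$.

We claim that $(v,0,0)$ is not in its closure. The function $t\mapsto\E\Var(Y\mid\cF_t)$ is nonincreasing and at most $\E Y^2$. So if $(s_Y)_+$ and $\int(\psi_Y)_+$ tend to zero, then $\sup_t(\psi_Y(t))_+$ does too. The claim now follows from $(\ast)$.

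By the Hahn--Banach theorem, there are $a,\gamma_0\ge0$ and a nonnegative $\dot\gamma\in L^\infty$ with
\[
\sup_{\mathcal C}\Big\{ax-\frac{\gamma_0}2s-\frac12\int_0^1\dot\gamma\psi\Big\}<av .
\]
Since $(\E h(B_1),0,0)\in\mathcal C$, we have $a>0$, and we normalize $a=1$. Since $s\ge-1/\alpha$ on $\mathcal C$, we may increase $\gamma_0$ slightly and assume $\gamma_0>0$. Set $\gamma(t)=\gamma_0+\int_0^t\dot\gamma$, $\mu=\gamma'/\gamma^2$ and $c=1/\gamma(1)$. Then \eqref{eq:lagrange} gives $\mathsf F(\mu,c)<v$.\qed

\subsection{Proof of Corollary \ref{cor:gap}}
Let $Y$ satisfy \eqref{eq:budget}. For $\nu\ge1$ and $x\in(0,1)$, put $t=1-x^2/\nu^2$. Then $\nu(B_1+Y)$ is the sum of three terms: an $\cF_t$-measurable variable, an independent $\normal(0,x^2)$ variable, and $\nu(Y-\E[Y\mid\cF_t])$. The last has $L^2$ norm at most $x/\sqrt\alpha$. With $\mathsf g\sim\normal(0,1)$, we obtain
\[
\big\|\dist(\nu(B_1+Y),\mathbb Z)\big\|_{L^2}\ge\inf_{\theta\in\R}\big\|\dist(\theta+x\mathsf g,\mathbb Z)\big\|_{L^2}-\frac x{\sqrt\alpha}.
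\]
As $x\to0$, the infimum is $(1-o(1))x$. Since $\alpha>1$, we can fix $x$ so that the right side is a positive number $2\eps$. The functions $u\mapsto\dist(\nu u,\mathbb Z)^2$, for $\nu\in[1,\Omega]$, are uniformly bounded and Lipschitz. So Theorems \ref{thm:main}$(a)$ and \ref{thm:set} give the negative statement, for any fixed $\Omega$.

For the positive statement we use Dirichlet's pigeonhole argument. Store the matrix rounded to accuracy $d^{-2}$, and call it $X'$. Divide the torus $(\R/\mathbb Z)^n$ into $\lceil2/\eps\rceil^n$ cubes of side at most $\eps/2$. The ball of radius $\Omega/2$ in $\R^d$ contains at least $(\Omega/2)^d$ points at mutual distances at least one. If $\Omega$ is a large enough constant, $X'$ maps two of them into the same cube. Their difference is $\nu w$, with $|w|=1$ and $\nu\in[1,\Omega]$. Every entry of $\nu Xw$ is within $\eps/2+o(1)$ of an integer, and exhaustive search finds $w$ from $X'$.\qed

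\begin{thebibliography}{99}\small
\bibitem{BKN} P. J. Bickel, G. Kur and B. Nadler. Projection pursuit in high dimensions. \emph{Proc. Natl. Acad. Sci. USA} 115, 2018.
\bibitem{Bol} E. Bolthausen. An iterative construction of solutions of the TAP equations for the Sherrington--Kirkpatrick model. \emph{Comm. Math. Phys.} 325, 2014.
\bibitem{CMW} M. Celentano, A. Montanari and Y. Wu. The estimation error of general first order methods. \emph{COLT}, 2020.
\bibitem{CM} H.-B. Chen and J.-C. Mourrat. On Hamilton--Jacobi equations and perceptron models. arXiv:2611.20870.
\bibitem{DKS} Y. Dagan, G. Kur and O. Shamir. Space lower bounds for linear prediction in the streaming model. arXiv:1902.03498.
\bibitem{DF} P. Diaconis and D. Freedman. Asymptotics of graphical projection pursuit. \emph{Ann. Statist.} 12, 1984.
\bibitem{DH} R. Dudeja and D. Hsu. Statistical-computational trade-offs in tensor PCA and related problems via communication complexity. arXiv:2204.07526.
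\bibitem{EMS} A. El Alaoui, A. Montanari and M. Sellke. Optimization of mean-field spin glasses. \emph{Ann. Probab.} 49, 2021.
\bibitem{Eld} R. Eldan. Gaussian-width gradient complexity, reverse log-Sobolev inequalities and nonlinear large deviations. \emph{Geom. Funct. Anal.} 28, 2018.
\bibitem{Fol} H. F\"ollmer. An entropy approach to the time reversal of diffusion processes. In \emph{Stochastic Differential Systems}, Springer, 1985.
\bibitem{GKPX} D. Gamarnik, E. C. K{\i}z{\i}lda\u{g}, W. Perkins and C. Xu. Geometric barriers for stable and online algorithms for discrepancy minimization. \emph{COLT}, 2023.
\bibitem{GS} D. Gamarnik and M. Sudan. Limits of local algorithms over sparse random graphs. \emph{Ann. Probab.} 45, 2017.
\bibitem{GPW} M. G\"o\"os, T. Pitassi and T. Watson. Query-to-communication lifting for BPP. \emph{FOCS}, 2017.
\bibitem{HS} B. Huang and M. Sellke. Tight Lipschitz hardness for optimizing mean field spin glasses. \emph{FOCS}, 2022.
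\bibitem{HSS} B. Huang, M. Sellke and N. Sun. Algorithmic threshold for high-dimensional projection pursuit I: general theory. arXiv:2608.29416.
\bibitem{JM} A. Javanmard and A. Montanari. State evolution for general approximate message passing algorithms, with applications to spatial coupling. \emph{Inf. Inference} 2, 2013.
\bibitem{JL} S. Jo and T. Lee. The exact online threshold for the asymmetric binary perceptron. arXiv:2609.02124.
\bibitem{Lan} E. C. Lance. Some properties of nest algebras. \emph{Proc. London Math. Soc.} 19, 1969.
\bibitem{Leh} J. Lehec. Representation formula for the entropy and functional inequalities. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 49, 2013.
\bibitem{LS} S. Li and T. Schramm. Some easy optimization problems have the overlap-gap property. \emph{COLT}, 2025.
\bibitem{LNW} Y. Li, H. L. Nguyen and D. P. Woodruff. Turnstile streaming algorithms might as well be linear sketches. \emph{STOC}, 2014.
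\bibitem{MW} A. Montanari and Y. Wu. Statistically optimal first order algorithms: a proof via orthogonalization. arXiv:2201.05101.
\bibitem{MZ22} A. Montanari and K. Zhou. Overparametrized linear dimensionality reductions: from projection pursuit to two-layer neural networks. arXiv:2206.06526.
\bibitem{MZ} A. Montanari and K. Zhou. Which exceptional low-dimensional projections of a Gaussian point cloud can be found in polynomial time? arXiv:2406.02970.
\bibitem{OAI} OpenAI. The free energy of the spherical random perceptron; The free energy of the Ising random perceptron. Preprints, github.com/openai/math, September 2026.
\bibitem{RM} R. Raz and P. McKenzie. Separation of the monotone NC hierarchy. \emph{Combinatorica} 19, 1999.
\bibitem{Sha} O. Shamir. Fundamental limits of online and distributed algorithms for statistical learning and estimation. arXiv:1311.3494.
\bibitem{SSV} V. Sharan, A. Sidford and G. Valiant. Memory-sample tradeoffs for linear regression with small error. arXiv:1904.08544.
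\bibitem{Tal} M. Talagrand. Transportation cost for Gaussian and other product measures. \emph{Geom. Funct. Anal.} 6, 1996.
\bibitem{Tro} J. A. Tropp. User-friendly tail bounds for sums of random matrices. \emph{Found. Comput. Math.} 12, 2012.
\end{thebibliography}
\end{document}
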